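\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}^1}
\newcommand{\HIw}{H^1_{\mathrm{Iw}}}
\newcommand{\Dcris}{\mathbb{D}_{\mathrm{cris}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Cole}{\mathrm{Col}}
\newcommand{\Fr}{\mathrm{Fr}}
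\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Qinf}{\QQ_\infty}
\newcommand{\Kinf}{K_\infty}
\newcommand{\rb}{\bar\rho}
\newcommand{\Lb}{\bar\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vpi}{\varpi}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Selmer groups of forms with an inner twist]{Vanishing of $\mu$-invariants at the prime $5$ for modular forms with a residual inner twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rb$ be an odd irreducible two-dimensional mod $5$ representation of $G_\QQ$ whose twist by the quadratic character of conductor $5$ is a Galois conjugate of $\rb$. We prove Conjecture A of Coates and Sujatha over $\QQ(\mu_{5^\infty})$ for every lift of $\rb$, with no assumption on the image. For a non-ordinary lift of any weight, we deduce that on each isotypic component at least one signed Selmer group is cotorsion with $\mu$-invariant zero. The theorem applies to infinitely many representations with non-solvable image. It also gives Iwasawa's conjecture $\mu_5=0$ for the quartic fields of signature $(2,1)$ that contain $\sqrt5$.
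\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $f$ be a newform that is non-ordinary at an odd prime $p$, with irreducible residual representation $\rb$. Hatley and Lei \cite{HL} compare the $\lambda$-invariants of the signed Selmer groups of $f$ with those of a congruent form, and prove a Kida formula for them. Both results assume that these groups are cotorsion with $\mu$-invariant zero. For elliptic curves, this vanishing is a conjecture of Perrin-Riou and Pollack \cite{PR,Pol}, parallel to Greenberg's conjecture at ordinary primes \cite{Gr}. Underlying all of these is Conjecture~A of Coates and Sujatha \cite{CS}, which says that the dual of the fine Selmer group is finitely generated over $\Zp$. Its one-dimensional case is the theorem of Ferrero and Washington \cite{FW}.

In dimension two there has been progress for very large and for very small primes. Geng and Zhai \cite{GZ} prove these conjectures for a fixed elliptic curve and all but finitely many $p$. Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} obtain an averaged version for a fixed newform of weight two. Both arguments bound modular symbols in absolute value, so $p$ must be large in terms of the form. He and Yan \cite{HY}, following Kim and Sun \cite{KS}, prove the vanishing of analytic $\mu$-invariants in weight two for $p=2,3$. For $p\ge5$ their result is conditional, because their unconditional theorem does not separate Teichm\"uller characters of the same parity.

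We do not prove the conjectures in general. We show that for $p=5$ the characters can be separated for a class of representations of unbounded conductor. Let $\omega$ be the mod $5$ cyclotomic character, so that $\omega^2$ cuts out $\QQ(\sqrt5)$. For a continuous, odd, irreducible $\rb:G_\QQ\to\GL_2(\bar\FF_5)$, consider the following hypothesis.
\begin{itemize}
\item[\textbf{(twist)}] $\rb^{\,\sigma}\cong\rb\otimes\omega^2$ for some automorphism $\sigma$ of $\bar\FF_5$, possibly the identity.
\end{itemize}
Our main results are as follows.
\begin{itemize}
\item Under \textbf{(twist)}, Conjecture A holds over $\QQ(\mu_{5^\infty})$ for every finitely ramified lift of $\rb$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:A}).
\item If such a lift comes from a non-ordinary newform of level prime to $5$, of any weight and slope, then on each isotypic component at least one of the two signed Selmer groups is cotorsion with $\mu=0$ (Corollary~\ref{cor:signed}).
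\item The cyclotomic $\ZZ_5$-extension of a quartic field of signature $(2,1)$ containing $\sqrt5$ has $\mu=0$ (Corollary~\ref{cor:quartic}).
\item Infinitely many $\rb$ with non-solvable image, attached to non-ordinary forms of weight $4$ and trivial nebentypus, satisfy \textbf{(twist)} (\S\ref{sec:examples}).
\end{itemize}
Elliptic curves with surjective mod $5$ representation do not satisfy \textbf{(twist)}. We return to this and other limitations in Remark~\ref{rk:limits}.

\subsection{Notation}

Throughout, $p\ge5$ is prime; we take $p=5$ from \S\ref{sec:twist} on. Let $\Qinf=\QQ(\mu_{p^\infty})$ and $\Gamma=\Gal(\Qinf/\QQ)=\Gamma_0\times\Delta$. Let $\Kinf=\Qinf^\Delta$, with layers $K_n$ of degree $p^n$. The letter $\theta$ denotes a character of $\Delta$, that is, a power of the Teichm\"uller character $\omega$.

Fix embeddings of $\bar\QQ$ into $\mathbb C$ and $\bar\QQ_p$. Let $E/\Qp$ be a sufficiently large finite extension, with integers $\cO$, uniformizer $\vpi$ and residue field $\FF$. Put $\Lambda=\cO[[\Gamma_0]]=\cO[[X]]$ and $\Lb=\FF[[X]]$.

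The set $\Sigma$ is a finite set of places containing $p$, $\infty$ and all ramified primes. For a $G_\QQ$-module $T$ we write
\[
T^*=\Hom(T,\mu_{p^\infty}),\qquad \HIw(T)=\varprojlim H^1(\QQ_\Sigma/K_n,T).
\]
The limit over the fields $\QQ(\mu_{p^n})$ is denoted $\bH(T)$, so that $\bH(T)^\theta=\HIw(T\otimes\theta^{-1})$. Its local counterpart at $p$ is $\bH_p(T)$.

Let $f$ be a newform of weight $k\ge2$, level $N$ prime to $p$ and nebentypus $\varepsilon$. We write $f^*$ for the conjugate form and $\rb_f$ for the residual representation of determinant $\varepsilon\omega^{k-1}$, which is always assumed absolutely irreducible. Let $T_f\subset V_f$ be Kato's lattice \cite[\S8.3]{Kato}. Put $\T_f=T_f(k-1)$ and $A_f=\T_f^*$. Then $A_f[\vpi]\cong\rb_f\otimes\omega^{2-k}$.

\subsection{Sketch of proofs}

Section~\ref{sec:selmer} reduces the statements about $\mu$-invariants to the finiteness of a residual fine Selmer group $R(\rb\otimes\theta)$.

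In Section~\ref{sec:symbols} we show that the modular symbols with $p$-power denominator are non-constant modulo $\vpi$. Section~\ref{sec:kato} deduces that Kato's Euler system is non-zero modulo $\vpi$ on at least one even and one odd component. Section~\ref{sec:ES} shows that $R(\rb\otimes\theta)$ is then finite for one $\theta$ of each parity. There we use Kolyvagin primes whose Frobenius acts by a scalar, which avoids any hypothesis on the image.

When $p=5$, the two characters of a given parity differ by $\omega^2$. The finiteness of $R(\rb\otimes\theta)$ is unaffected by automorphisms of the coefficient field, so \textbf{(twist)} carries it from one character to the other. This is done in Section~\ref{sec:twist}.

\section{Fine and signed Selmer groups}\label{sec:selmer}

\subsection{Definition of the Selmer groups}

For a discrete $p$-primary module $A$, the fine Selmer group over $\Kinf$ is
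\[
R(A)=\ker\Big(H^1(\QQ_\Sigma/\Kinf,A)\to\prod_{w\mid v,\ v\in\Sigma}H^1(K_{\infty,w},A)\Big).
\]
It does not depend on $\Sigma$. The fine Selmer group over $\Qinf$ is $\bigoplus_\theta R(A\otimes\theta)$.

\begin{lemma}\label{lem:residual}
Let $A$ be cofree of finite corank over $\cO$. If $R(A[\vpi])$ is finite, then $R(A)^\vee$ is finitely generated over $\cO$.
\end{lemma}
\begin{proof}
The preimage of $R(A)[\vpi]$ in $H^1(\QQ_\Sigma/\Kinf,A[\vpi])$ surjects onto $R(A)[\vpi]$. It localizes into the finite group $\prod_wH^0(K_{\infty,w},A)/\vpi$, with kernel $R(A[\vpi])$. So $R(A)[\vpi]$ is finite, and Nakayama's lemma applies.
\end{proof}

Let $\NN=\NN(\T_f)$ be the Wach module, which is free of rank two over $\cO[[\pi]]$. Since the Hodge--Tate weights of $\T_f$ are $0$ and $k-1$, we have
\begin{equation}\label{eq:wach}
(\vp(\pi)/\pi)^{k-1}\vp^*\NN\subset\NN\subset\vp^*\NN .
\end{equation}
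By purity, $V_f(k-1)$ has no trivial quotient over $\Qp$. Hence $\bH_p(\T_f)\cong\NN^{\psi=1}$ by \cite[Theorem A.3]{B03}.

Suppose that $f$ is non-ordinary. As in \cite{LLZ} and \cite[\S2.1]{HL}, choose a basis $n_1,n_2$ of $\NN$ such that the elements $(1+\pi)\vp(n_i)$ form an $\cO[[\Gamma]]$-basis of $(\vp^*\NN)^{\psi=0}$. The Coleman maps $\Cole_1,\Cole_2$ are the coordinates of
\[
1-\vp:\NN^{\psi=1}\to(\vp^*\NN)^{\psi=0}.
\]
The signed Selmer group $\Sel_i(A_f/\Qinf)$ is defined by the annihilator of $\ker\Cole_i$ at $p$ and by the unramified conditions elsewhere. Write $\mathcal X_i$ for its Pontryagin dual. Poitou--Tate duality gives an exact sequence
\begin{equation}\label{eq:PT}
\bH(\T_f)^\theta\xrightarrow{\Cole_i}(\mathrm{Im}\,\Cole_i)^\theta\to\mathcal X_i^\theta\to R(A_f\otimes\theta)^\vee\to0 .
\end{equation}
The module $\bH(\T_f)^\theta$ is free of rank one over $\Lambda$ by \cite[Theorem 12.4(3)]{Kato}.

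\subsection{Relation between fine and signed Selmer groups}

\begin{proposition}\label{prop:signed}
Let $f$ be non-ordinary and put $W=(\T_f/\vpi)\otimes\theta^{-1}$. If $R(W)$ and $R(W^*)$ are finite, then $\mathcal X_i^\theta$ is finitely generated over $\cO$ for at least one $i\in\{1,2\}$.
\end{proposition}
\begin{proof}
Let $x$ generate $\bH(\T_f)^\theta$. Its image $\bar x=(x_n)\in\HIw(W)$ is non-zero, say $x_m\ne0$. Restriction maps are injective because $H^0(\Kinf,W)=0$. Therefore
\[
X^{p^n-p^m}x_n=\mathrm{res}(x_m)\neq0\qquad(n\ge m).
\]
We claim that the localization of $\bar x$ at $p$ is not $\Lb$-torsion. The local Iwasawa cohomology groups of $W$ away from $p$ are finite. So if the claim failed, some $X^C\bar x$ would be locally trivial everywhere. Then $X^Cx_n$ would generate a submodule of $R(W)$ of length at least $p^n-p^m-C$ for all $n$, which is impossible.

Next, the kernel and cokernel of $1-\vp$ are finitely generated over $\cO$. The kernel lies in $H^0(\Qp(\mu_{p^\infty}),\T_f)$. For the cokernel, take $y\in(\vp(\pi)^k\vp^*\NN)^{\psi=0}$. By \eqref{eq:wach} we have $\vp^j(y)\in\vp^{j+1}(\pi)\pi^{k-1}\NN$. So $\sum_j\vp^j(y)$ converges to a preimage of $y$ in $\NN^{\psi=1}$. Thus the cokernel is a subquotient of $\vp^*\NN/\vp(\pi)^k$.

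If $\vpi$ divided both $\Cole_1(x)$ and $\Cole_2(x)$, it would follow that some distinguished polynomial sends the localization of $x$ into $\vpi\bH_p(\T_f)$. This contradicts the claim. Hence $\Lambda/\Cole_i(x)$ is finitely generated over $\cO$ for some $i$. We conclude by \eqref{eq:PT} and Lemma~\ref{lem:residual}.
\end{proof}

\section{Modular symbols with $p$-power denominator}\label{sec:symbols}

The principle that symbols of $p$-power denominator detect the non-Eisenstein homology is due to Kim and Sun \cite{KS}; a strong form in weight two is \cite[Theorem 1.4]{HY}. We give a direct proof of the variant that we need. In this section and the next, we assume the following.
\begin{itemize}
\item[\textbf{(FL)}] $2\le k\le p-1$ and $N\ge5$.
\end{itemize}

Put $g=k-2$, and let $\cP$ be the module of integral polynomials in $z$ of degree at most $g$. A \emph{symbol} is a function $\phi(x,y;P)$ of $x,y\in\mathbb P^1(\QQ)$ and $P\in\cP$ that is linear in $P$ and satisfies $\phi(x,y;P)+\phi(y,w;P)=\phi(x,w;P)$. An integral matrix $\alpha=\sm abcd$ of non-zero determinant acts by
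\[
(\phi|\alpha)(x,y;P)=\phi\big(\alpha x,\alpha y;(a-cz)^gP(\alpha^{-1}z)\big).
\]
The map sending a cusp form $h$ to $\phi_h(x,y;P)=\int_x^yh(z)P(z)\,dz$ is Hecke equivariant. A $\Gamma_1(M)$-invariant symbol has a class in $H^1(\Gamma_1(M),\Hom(\cP,\cdot))$. This class vanishes exactly when $\phi(x,y;\cdot)=b(y)-b(x)$ for a $\Gamma_1(M)$-equivariant function $b$ on $\mathbb P^1(\QQ)$.

\begin{lemma}\label{lem:boundary}
Let $M$ be a multiple of $N$ prime to $p$.
\begin{enumerate}
\item There is a prime $r\equiv1\bmod Mp$ with $a_r(f)\not\equiv2\bmod\vpi$.
\item Let $\phi$ be an $\FF$-valued symbol on $\Gamma_1(M)$ with $\phi|T_r=a_r(f)\phi$ for all primes $r\equiv1\bmod Mp$. If the class of $\phi$ vanishes, then $\phi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) failed, Chebotarev's theorem would show that $\rb_f(G_{\QQ(\mu_{Mp})})$ is a normal $p$-subgroup of the image. It would then be trivial by irreducibility, and $\rb_f$ would have abelian image. This is absurd.

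For (2), take $r$ as in (1). The $r+1$ matrices defining $T_r$ may be chosen congruent to the identity modulo $Mp$. They fix the cusps of $\Gamma(Mp)$ and act trivially on $\cP/p$. Hence $b|T_r=2b$, and so $(a_r(f)-2)\phi=0$.
\end{proof}

We write $[x;P]=\phi(\infty,x;P)$ and $[x]=[x;1]$.

\begin{lemma}\label{lem:generation}
Let $\phi$ be a symbol on $\Gamma_0(M)$ with a nebentypus, where $p\nmid M$. If $[x;P]=0$ for all $x\in\ZZ[1/p]$ and $P\in\cP$, then the class of $\phi$ on $\Gamma_1(M)$ vanishes.
\end{lemma}
\begin{proof}
Write $x\sim y$ if $\phi(x,y;\cdot)=0$. This equivalence relation is stable under $\Gamma_0(M)$. Let $G\subset\SL_2(\ZZ[1/p])$ be generated by the matrices $\sm1t01$ and $\sm10{Mt}1$ with $t\in\ZZ[1/p]$.

If $\delta\in G$, then the denominator of $\delta\infty$ is divisible by $M$. So $\delta=\alpha\beta$, with $\alpha\in\Gamma_0(M)$ and $\beta\in\SL_2(\ZZ[1/p])$ upper triangular. Since $\beta0\in\ZZ[1/p]$, we get $\delta\infty\sim\delta0$. Each generator $u$ fixes $\infty$ or $0$, and in either case $\delta u\infty\sim\delta\infty$. By induction, $\delta\infty\sim\infty$ for all $\delta\in G$.

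By Vaserstein's theorem \cite{Vas,Liehl}, $G$ consists of all matrices in $\SL_2(\ZZ[1/p])$ congruent to $\sm1*01$ modulo $M$. In particular $G$ contains $\Gamma_1(M)$, so $b(x)=[x;\cdot]$ is $\Gamma_1(M)$-equivariant.
\end{proof}

\begin{proposition}\label{prop:symbols}
Let $\phi\ne0$ be an $\FF$-valued symbol on $\Gamma_0(N)$ with the nebentypus and Hecke eigenvalues of $f$. Then there are $n\ge2$ and $a$ prime to $p$ such that
\[
[a/p^n]\ne[a/p^n+1/p].
\]
\end{proposition}
\begin{proof}
Suppose not. Let $c(P)$ be the coefficient of $z^g$ in $P$. In characteristic $p$, the relation $\phi|T_p=a_p\phi$ reads
\[
a_p[x;P]=\sum_{b=0}^{p-1}P(-b)\Big[\frac{x+b}p\Big]+\varepsilon(p)c(P)[px;z^g].
\]
Let $x\in\ZZ[1/p]\setminus\ZZ$. By assumption $[(x+b)/p]$ does not depend on $b$. Also $\sum_bP(-b)=0$, because $g\le p-2$. Hence
\begin{equation}\label{eq:hecke}
a_p[x;P]=\varepsilon(p)c(P)[px;z^g]\qquad(x\in\ZZ[1/p]\setminus\ZZ).
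\end{equation}
We also have $[y+j;P(z)]=[y;P(z+j)]$ for $j\in\ZZ$.

Suppose that $a_p=0$ in $\FF$. Then $[y;z^g]=0$ for all $y\in\ZZ[1/p]\setminus p\ZZ$. Thus, for any $y\in\ZZ[1/p]$, we have $[y;(z+j)^g]=0$ for at least $p-1$ classes $j$ modulo $p$. These polynomials span $\cP/p$, so $[y;\cdot]=0$.

Suppose that $a_p\ne0$. Iterating \eqref{eq:hecke} gives
\[
[a/p^n;P]=(\varepsilon(p)/a_p)^nc(P)\,[0;(z+a)^g]\qquad(n\ge1,\ p\nmid a),
\]
while $[a;P]=[0;P(z+a)]$ for $a\in\ZZ$. These values depend on $a$ only modulo $p$.

Choose a prime $r\equiv1\bmod Np$ with $a_r\neq2$ in $\FF$. In both cases $[rx;P]=[x;P]$ for all $x\in\ZZ[1/p]$. So the symbol $\phi'=\phi|\sm r001-\phi$, of level $Nr$, satisfies the hypothesis of Lemma~\ref{lem:generation}. By Lemma~\ref{lem:boundary}, $\phi'=0$. Its trace from $\Gamma_1(N)\cap\Gamma_0(r)$ to $\Gamma_1(N)$ is $(a_r-r-1)\phi=(a_r-2)\phi$, which is non-zero. This is a contradiction.
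\end{proof}

\section{Kato's zeta elements modulo $\vpi$}\label{sec:kato}

In this section $f$ may be ordinary or not. Let $\phi_f^\pm$ be the components of $\phi_f$ under $\sm{-1}001$. Choose periods $\Omega_f^\pm$ such that $\phi_f^\pm/\Omega_f^\pm$ is algebraic, $\cO$-valued and non-zero modulo $\vpi$. Let $D=\NN/\pi\NN$, which is a lattice in $\Dcris(V_f(k-1))$. For $z\in\bH_p(\T_f)\otimes\QQ$, let $z_n$ be its image over $\Qp(\mu_{p^n})$.

We use two results of Kato.
\begin{itemize}
\item[(K1)] \cite[Theorem 12.5(1), with $r=1$]{Kato}. There is a linear map $\delta\mapsto z_\delta$ from $V_f$ to $\bH(\T_f)\otimes\QQ$ with the following property. Let $\delta$ be an algebraic Betti class and write $\exp^*(z_{\delta,n})=y_n\cdot f$. Then $y_n$ is algebraic, and for $\chi$ primitive modulo $p^n$ with $n\ge1$,
\[
\sum_{\tau\in\Gal(\QQ(\mu_{p^n})/\QQ)}\chi(\tau)\tau(y_n)\,\mathrm{per}(f)^{\pm}=(2\pi i)^{k-2}L(f^*,\chi,1)\,\delta^{\pm},
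\]
where $\pm=(-1)^k\chi(-1)$.
\item[(K2)] \cite[Theorem 12.6 and Example 13.3]{Kato}. The $\cO[[\Gamma]]$-span of the $z_\delta$ with $\delta\in T_f$ has a submodule of finite index generated by classes in $\bH(\T_f)$ that extend to Euler systems for $\T_f$.
\end{itemize}

\begin{lemma}\label{lem:periods}
There are $\delta\in T_f$, a generator $\nu$ of $\Fil^0D$ and units $u_\pm\in\cO^\times$ with the following property. If $\exp^*(z_{\delta,n})=y_n\nu$, then for all primitive $\chi$ modulo $p^n$,
\[
\sum_\tau\chi(\tau)\tau(y_n)=u_{\chi(-1)}\frac{L(f^*,\chi,1)}{2\pi i\,\Omega_{f^*}^{\chi(-1)}}.
\]
\end{lemma}
\begin{proof}
All stable lattices in $V_f$ are homothetic, and the statement is invariant under homothety. We may therefore replace $T_f$ by the intersection of the $f$-eigenspace with $H^1(\Gamma_1(N),\Hom(\cP,\cO))$. The latter group is torsion-free because $g<p$. By Lemma~\ref{lem:boundary}, the classes $\delta^\pm$ of $\phi_f^\pm/\Omega_f^\pm$ are non-zero modulo $\vpi$, so they form a basis of $T_f$. Put $\delta=\delta^++\delta^-$. Up to sign, $\mathrm{per}(f)^\pm=(2\pi i)^{k-1}\Omega_f^\pm\delta^\pm$.

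Under \textbf{(FL)}, $D$ is the Fontaine--Laffaille module of $\T_f$ \cite[\S V.2]{B04}. The integral comparison theorem \cite{FJ} identifies the last step of the filtration on the Fontaine--Laffaille module of the cohomology with the $\cO$-integral modular forms of weight $k$ (see also \cite[\S1]{DFG}). By the $q$-expansion principle, we may take $\nu=f$.

Now (K1) gives the formula with $\Omega_f^{(-1)^k\chi(-1)}$ in the denominator. The matrix $\sm0{-1}N0$ is an automorphism of the $\cO$-valued symbols and of the $\cO$-integral forms. It sends $f$ to a unit multiple of $f^*$, and it multiplies signs by $(-1)^k$. Hence $\Omega_f^{(-1)^k\eta}/\Omega_{f^*}^\eta$ is a unit for each sign $\eta$.
\end{proof}

\begin{lemma}\label{lem:integral}
For $z\in\bH_p(\T_f)$ and $n\ge1$, we have $p^n\exp^*(z_n)\in\Zp[\mu_{p^n}]\otimes D$.
\end{lemma}
\begin{proof}
View $z$ in $\NN^{\psi=1}$. By \cite[Theorem II.6]{B03}, $p^n\exp^*(z_n)$ is the coefficient of $t^0$ in $\vp^{-n}(z)$, where $\vp^{-n}(\pi)=\zeta_{p^n}e^{t/p^n}-1$. Let $n_1,n_2$ be a basis of $\NN$. By \eqref{eq:wach} we may write $z=\sum h_i(\pi)\vp^n(n_i)$ with $h_i\in\cO[[\pi]]$. The coefficient in question is then $\sum h_i(\zeta_{p^n}-1)\,(n_i\bmod\pi)$.
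\end{proof}

\begin{proposition}\label{prop:kato}
For each sign $\eta$, there are a character $\theta$ with $\theta(-1)=\eta$ and an Euler system for $\T_f\otimes\theta^{-1}$ whose image in $\HIw((\T_f/\vpi)\otimes\theta^{-1})$ is non-zero.
\end{proposition}
\begin{proof}
Suppose not, and let $e$ be the sum of the idempotents of the $\theta$ with $\theta(-1)=\eta$. Euler systems may be twisted by $\theta^{-1}$ \cite[\S2.4]{Rubin}. So $e$ sends all the classes in (K2) into $\vpi\bH(\T_f)$. Since $\bH(\T_f)$ is free, the module $(\bH(\T_f)\otimes\QQ)/\vpi\bH(\T_f)$ has no non-zero finite submodule. Hence $ez_\delta\in\vpi\bH(\T_f)$, with $\delta$ as in Lemma~\ref{lem:periods}.

Fix $n\ge2$. By Lemma~\ref{lem:integral} we can write $p^ney_n=\sum_{b\bmod p^n}c_b\zeta_{p^n}^b$ with $c_b\in\vpi\cO$. Let $\phi=\phi_{f^*}^\eta/\Omega_{f^*}^\eta$, and let $G(\chi)$ denote the Gauss sum. For primitive $\chi$ modulo $p^n$ with $\chi(-1)=\eta$, Birch's formula and Lemma~\ref{lem:periods} give
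\[
u_\eta\sum_a\bar\chi(a)[a/p^n]=u_\eta\,G(\bar\chi)\frac{L(f^*,\chi,1)}{2\pi i\,\Omega^\eta_{f^*}}
=\frac{G(\bar\chi)G(\chi)}{p^n}\sum_a\bar\chi(a)c_a=\eta\sum_a\bar\chi(a)c_a .
\]
For primitive $\chi$ of the other parity, the two outer sums vanish.

Thus the function $a\mapsto u_\eta[a/p^n]-\eta c_a$ on $(\ZZ/p^n\ZZ)^\times$ is orthogonal to every primitive character. It therefore depends only on $a$ modulo $p^{n-1}$. It follows that $[a/p^n]\equiv[a/p^n+1/p]\bmod\vpi$ for all $n\ge2$ and all $a$ prime to $p$. This contradicts Proposition~\ref{prop:symbols} for $f^*$.
\end{proof}

\section{An Euler system argument modulo $\vpi$}\label{sec:ES}

The bounds of Kato and Rubin at the prime $(\vpi)$ of $\Lambda$ require a Galois element whose coinvariants are free of rank one. We only need a vanishing statement, and for this we can do without such an element. Euler system arguments without large image hypotheses are also the subject of \cite{ES}.

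\begin{proposition}\label{prop:ES}
Let $T$ be a finitely ramified representation of $G_\QQ$, free of rank two over $\cO$, such that $W=T/\vpi$ is absolutely irreducible. Suppose that some Euler system for $T$ has non-zero image $z\in\HIw(W)$. Then $R(W^*)$ is finite.
\end{proposition}

Let $G_0$ be the Galois group over $\QQ$ of the field $L_0$ cut out by $W$ and $\mu_p$.

\begin{lemma}\label{lem:group}
The group $G_0$ has no quotient of order $p$, and $H^i(G_0,W)=H^i(G_0,W^*)=0$ for $i=0,1$.
\end{lemma}
\begin{proof}
This is clear if $p\nmid|G_0|$. Otherwise, Dickson's classification shows that the commutator subgroup is $\SL_2(\FF_q)$ for a power $q$ of $p$, and that it has index prime to $p$. It contains a central element of $G_0$ that acts by $-1$ on $W$ and on $W^*$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ES}]
By Shapiro's lemma,
\[
\HIw(W)=\varprojlim H^1(\QQ_\Sigma/\QQ,W_j),\qquad H^1(\QQ_\Sigma/\Kinf,W^*)=\varinjlim H^1(\QQ_\Sigma/\QQ,W_j^*).
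\]
Here $W_j=W\otimes\Lb/X^j$, and a suitable generator $\gamma$ of $\Gamma_0$ acts on the second factor by $1+X$. There is a perfect equivariant $\Lb$-bilinear pairing
\[
\langle\ ,\ \rangle:W_j\times W_j^*\to(\Lb/X^j)(1).
\]
Since $W$ and $W^*$ have no invariants, the inclusions $X^iW_j\subset W_j$ and $X^iW_j^*\subset W_j^*$ are injective on $H^1(\QQ,\cdot)$. Suppose that $R(W^*)$ is infinite.

\emph{Step 1: two classes of large order.} Let $z_j$ be the image of $z$ in $H^1(\QQ,W_j)$. If $z_C\ne0$, then $X^{j-C}z_j\ne0$ for all $j\ge C$.

The module $R(W^*)$ is cofinitely generated over $\Lb$, so it contains a non-zero divisible submodule. Hence, for every $j$, it has an element $y'\in H^1(\QQ_\Sigma/\QQ,W_j^*)$ with $X^{j-1}y'\ne0$. The localization of $y'$ at a prime $v\in\Sigma$ lies in a quotient of the finite group $\prod_{w\mid v}H^0(K_{\infty,w},W^*)$. After multiplying by a fixed power of $X$ and enlarging $C$, we obtain classes $y_j$ that are locally trivial on $\Sigma$ and satisfy $X^{j-C}y_j\ne0$.

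Fix $s=p^n>2C+1$. Put $M=W_{2s}/X^s$ and $M'=W_{2s}^*/X^s$. Let $\bar z$ and $\bar y$ be cocycles representing the images of $z_{2s}$ and $y_{2s}$ in $H^1(\QQ,M)$ and $H^1(\QQ,M')$. Neither class is killed by $X^{s-C}$. The pairing induces a perfect pairing $M\times M'\to(\Lb/X^s)(1)$.

\emph{Step 2: choice of a Frobenius element.} Let $L=L_0K_{n+1}$. By Lemma~\ref{lem:group}, we have $\Gal(L/\QQ)=G_0\times\Gal(K_{n+1}/\QQ)$, and restriction to $G_L$ is injective on $H^1(\QQ,M)$ and on $H^1(\QQ,M')$.

The $\FF$-span of $\bar z(G_L)$ is a Galois submodule of $M$. By absolute irreducibility it equals $X^iM$ for some $i$. It is not killed by $X^{s-C}$, so it contains $X^CM$. Similarly, the span of $\bar y(G_L)$ contains $X^CM'$.

Choose $\tilde\gamma\in G_{L_0}$ mapping to $\gamma$, and put $h_0=\tilde\gamma^s$. This element acts trivially on $M$ and $M'$. We claim that
\begin{equation}\label{eq:frob}
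\langle\bar z(h_0h),\bar y(h_0h)\rangle\ne0\quad\text{for some }h\in G_L.
\end{equation}
We have $\bar z(h_0h)=\bar z(h_0)+\bar z(h)$, and likewise for $\bar y$. If the claim were false, taking second differences would give
\[
\langle\bar z(h),\bar y(h')\rangle+\langle\bar z(h'),\bar y(h)\rangle=0\qquad(h,h'\in G_L).
\]
Replacing $h$ by $\tilde\gamma h\tilde\gamma^{-1}$ multiplies the first term by $1+X$ and the second by $(1+X)^{-1}$. Hence $X\langle\bar z(h),\bar y(h')\rangle=0$ for all $h,h'$. This forces $X^{2C+1}=0$ in $\Lb/X^s$, contrary to the choice of $s$. So \eqref{eq:frob} holds.

By Chebotarev's theorem, there is a prime $\ell\notin\Sigma$ whose Frobenius agrees with such an $h_0h$ on a finite Galois extension of $\QQ$ containing $L$ through which our cocycles factor. Then $\ell\equiv1\bmod p$, and $\Fr_\ell$ acts on $W_{2s}$ by the scalar $u=1+X^s$.

\emph{Step 3: the derivative class.} Let $\cO'=\cO[\pi']$ with $\pi'^{2s}=\vpi$. Let $T'$ be the twist of $T\otimes\cO'$ by the character $\gamma\mapsto1+\pi'$ of $\Gamma_0$. Then $\cO'/\vpi=\Lb/X^{2s}$ and $T'/\vpi=W_{2s}$. Twisting gives an Euler system for $T'$ whose bottom class reduces to $z_{2s}$ \cite[Chapter 6]{Rubin}. Since $(u-1)^2=0$, its Euler factor at $\ell$ is congruent modulo $\vpi$ to
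\[
(1-ux)^2=(x-1)Q(x),\qquad Q(x)=u^2x-1 .
\]
Thus $\vpi$ divides both $\ell-1$ and the value of the Euler factor at $1$.

Under these two conditions, \cite[Theorems 4.5.1 and 4.5.4]{Rubin} provide a class $\kappa\in H^1(\QQ,W_{2s})$, unramified outside $\Sigma\cup\{\ell\}$, whose value on a generator of tame inertia at $\ell$ is
\[
Q(\Fr_\ell^{-1})\,z_{2s}(\Fr_\ell)=X^sz_{2s}(\Fr_\ell).
\]
So the local Tate pairing of $\kappa$ and $y_{2s}$ at $\ell$ is a unit multiple of
\[
X^s\langle z_{2s}(\Fr_\ell),y_{2s}(\Fr_\ell)\rangle\in\Lb/X^{2s}.
\]
This is non-zero by \eqref{eq:frob}. All other local pairings vanish, because $y_{2s}$ is trivial on $\Sigma$ and both classes are unramified at the remaining primes. This contradicts global reciprocity.
\end{proof}

Combining Propositions~\ref{prop:kato} and~\ref{prop:ES}, we obtain the following.

\begin{corollary}\label{cor:onebranch}
Suppose that $f$ satisfies \textbf{(FL)}. Then $R(\rb_f\otimes\theta)$ is finite for at least one even $\theta$ and at least one odd $\theta$.
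\end{corollary}

\section{Inner twists and the vanishing of $\mu$-invariants}\label{sec:twist}

From now on $p=5$, and $\rb$ is continuous, odd and irreducible over $\bar\FF_5$.

\begin{lemma}\label{lem:weight}
If $\rb$ satisfies \textbf{(twist)}, then some $\rb\otimes\omega^j$ is isomorphic to $\rb_f$ for a newform $f$ of weight $3$ or $4$ that satisfies \textbf{(FL)}.
\end{lemma}
\begin{proof}
Inertia at $5$ acts on the semisimplification of $\rb|_{G_{\QQ_5}}$ by two characters. Raising to the fifth power preserves this pair, hence so does $\sigma$. By \textbf{(twist)}, the pair has the form $\{\xi,\xi\omega^2\}$.

If $\xi$ has level one, then a twist of $\rb$ by a power of $\omega$ restricts to $\sm{\omega^2}*01$ on inertia. Its Serre weight is $3$. Otherwise $\xi=\omega_2^b$, where $\omega_2$ is a fundamental character of level two, and $\xi^5=\xi\omega^2$. Since $\omega=\omega_2^6$, we get $b\equiv3\bmod6$. So a twist of $\rb$ restricts to $\omega_2^3\oplus\omega_2^{15}$, and its Serre weight is $4$.

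Serre's conjecture \cite{KW} supplies a newform of this weight and of level $N$ prime to $5$. There are no cusp forms of weight at most $4$ and level at most $4$, so $N\ge5$.
\end{proof}

\begin{theorem}\label{thm:main}
If $\rb$ satisfies \textbf{(twist)}, then $R(\rb\otimes\theta)$ is finite for every $\theta$.
\end{theorem}
\begin{proof}
Realize $\rb$ over $\FF$. By Lemma~\ref{lem:weight} and Corollary~\ref{cor:onebranch}, at least one of $R(\rb\otimes\theta)$ and $R(\rb\otimes\theta\omega^2)$ is finite. Since $\theta$ takes values in $\FF_5^\times$, we have $(\rb\otimes\theta)^\sigma\cong\rb\otimes\theta\omega^2$. So $\rb\otimes\theta$ and $\rb\otimes\theta\omega^2$ are isomorphic as $\FF_5[G_\QQ]$-modules. Their fine Selmer groups are therefore isomorphic, and both are finite.
\end{proof}

Note that \textbf{(twist)} is preserved by duality and by twisting by powers of $\omega$.

\begin{corollary}\label{cor:A}
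Let $T$ be a finitely ramified representation of $G_\QQ$, free of rank two over $\cO$, whose reduction is odd, absolutely irreducible and satisfies \textbf{(twist)}. Then the dual of the fine Selmer group of $T\otimes E/\cO$ over $\QQ(\mu_{5^\infty})$ is finitely generated over $\ZZ_5$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:residual} to each $\theta$.
\end{proof}

\begin{corollary}\label{cor:signed}
Let $f$ be a newform of any weight $k\ge2$ and of level prime to $5$, non-ordinary at $5$, such that $\rb_f$ satisfies \textbf{(twist)}. For every $\theta$ there is an $i\in\{1,2\}$ such that $\mathcal X_i^\theta$ is $\Lambda$-torsion with $\mu$-invariant zero.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} gives both hypotheses of Proposition~\ref{prop:signed}.
\end{proof}

\begin{corollary}\label{cor:quartic}
Let $F$ be a quartic field of signature $(2,1)$ containing $\sqrt5$, with Galois closure $\tilde F$. The cyclotomic $\ZZ_5$-extensions of $F$, of $\tilde F$, and of every finite Galois $5$-extension of $\tilde F$ have $\mu=0$.
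\end{corollary}
\begin{proof}
Let $\xi$ be the quadratic character of $F/\QQ(\sqrt5)$, with values in $\FF_5^\times$, and let $\rb$ be its induction to $G_\QQ$. The character $\xi$ has opposite signs at the two real places, so $\rb$ is odd and absolutely irreducible. Being induced from $\QQ(\sqrt5)$, it satisfies \textbf{(twist)} with $\sigma=1$.

The group $\Gal(\tilde F/\QQ)$ is dihedral of order $8$. Its regular representation over $\FF_5$ is the sum of four characters and two copies of $\rb$. The fine Selmer groups of the characters are finite by \cite{FW}, and $R(\rb)$ is finite by Theorem~\ref{thm:main}. By Shapiro's lemma, $\tilde F\Kinf$ has only finitely many cyclic extensions of degree $5$ that are unramified everywhere and split above $5$. There are finitely many primes above $5$, so $\mu=0$ for $\tilde F$. The vanishing passes to subfields, and to Galois $5$-extensions by Iwasawa's theorem \cite{Iw}.
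\end{proof}

\section{Hypotheses and examples}\label{sec:examples}

We end with two further sources of representations that satisfy \textbf{(twist)}.

\begin{example}
Let $f$ be a newform of any level whose nebentypus is $\left(\frac{\cdot}5\right)$. Then $\overline{a_\ell(f)}=\left(\frac\ell5\right)a_\ell(f)$ for almost all $\ell$. Let $\mathfrak p$ be a prime of the coefficient field above $5$ that is stable under complex conjugation. Conjugation induces an automorphism $\sigma$ of the residue field. If the residual representation at $\mathfrak p$ is irreducible, a comparison of traces and determinants shows that it satisfies \textbf{(twist)}. Corollary~\ref{cor:A} therefore applies to the $\mathfrak p$-adic representation of $f$.
\end{example}

\begin{example}
Consider the \'etale algebra $\QQ\times\QQ(\sqrt5,\sqrt{-2})$. It has square discriminant, so it defines a homomorphism $G_\QQ\to A_5=\mathrm{PSL}_2(\FF_5)$. The obstruction to lifting it to $\SL_2(\FF_5)$ lies in $\mathrm{Br}(\QQ)[2]$.

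This obstruction is non-trivial at $\infty$, since involutions lift to elements of order $4$. It is non-trivial at $5$, since the decomposition group is $(\ZZ/2\ZZ)^2$ and $\QQ_5$ has no quaternion extension of degree $8$. It is trivial at the unramified primes, and hence at $2$ by the product formula. The obstruction to extracting a square root of $\omega$ has the same local invariants.

By Mestre's construction \cite{Mes}, our algebra is a fibre of a regular $A_5$-extension of $\QQ(t)$ with constant obstruction. Hilbert's irreducibility theorem gives infinitely many $A_5$-extensions of $\QQ$ with this obstruction. Each of them lifts to a representation
\[
\rb:G_\QQ\to\SL_2(\FF_5)\cdot\mu_8\subset\GL_2(\FF_{25}),\qquad\det\rb=\omega.
\]
The Frobenius $\sigma$ of $\FF_{25}$ sends $h\zeta$ to $h\zeta^5=h\zeta\det(h\zeta)^2$, for $h\in\SL_2(\FF_5)$ and $\zeta\in\mu_8$. So \textbf{(twist)} holds.

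The determinant is an odd power of $\omega$, so we are in the second case of the proof of Lemma~\ref{lem:weight}. Thus a twist of $\rb$ by a power of $\omega$ comes from a non-ordinary newform of weight $4$ and trivial nebentypus. Corollary~\ref{cor:signed} applies to that form and to all non-ordinary forms of level prime to $5$ congruent to it.
\end{example}

\begin{remark}\label{rk:limits}
Corollary~\ref{cor:signed} does not say which of the two signed Selmer groups has $\mu=0$, and we do not prove that both do. For an elliptic curve with good reduction at $5$ and surjective mod $5$ representation, Corollary~\ref{cor:onebranch} only gives Conjecture A over $\Kinf$ for the curve or for its quadratic twist by $5$. For $p\ge7$, a comparison of determinants on inertia shows that the only non-trivial power of $\omega$ that can be an inner twist is the quadratic one. This is not enough to reach all $(p-1)/2$ characters of a given parity.
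\end{remark}

\end{document}
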